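\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\scA}{\mathcal{A}}
\newcommand{\scB}{\mathcal{B}}
\newcommand{\scD}{\mathcal{D}}
\newcommand{\scF}{\mathcal{F}}
\newcommand{\scH}{\mathcal{H}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Stab}{\operatorname{Stab}}
\newcommand{\Auteq}{\operatorname{Auteq}}
\newcommand{\coh}{\operatorname{coh}}
\newcommand{\rep}{\operatorname{rep}}
\newcommand{\rk}{\operatorname{rk}}
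\renewcommand{\labelenumi}{(\roman{enumi})}

\title{Stability Conditions on Higher-Dimensional\\ Abelian Quotient Singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the connectedness theorem of Ishii, Ueda, and Uehara for
$A_n$-singularities fails in every dimension $d\ge 4$. For large $n$, the
space of stability conditions on a toric crepant resolution of
$u_1\cdots u_d=z^n$ has infinitely many connected components. The same holds
for the equivariant categories of almost all Gorenstein cyclic quotient
singularities of large prime order. The proof turns the M\"obius--Kantor
configuration into a spherical object which is not isomorphic to its complex
conjugate.
\end{abstract}

\section{Introduction}

Bridgeland \cite{Br1} attached to a triangulated category a complex manifold
of stability conditions, on which the autoequivalence group acts. For
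Calabi--Yau categories one hopes to compute the group from this action. In
practice one understands a single connected component, and the method sees
only the autoequivalences which preserve it. Bridgeland \cite{Br2}
conjectured for $K3$ surfaces that all autoequivalences do so, and that the
component is simply-connected.

Ishii, Ueda, and Uehara \cite{IUU} proved the local version for the minimal
resolutions of the surface singularities $u_1u_2=z^n$: the whole space of
stability conditions is connected and simply-connected. Later work in low
dimensions points the same way. For the 2-Calabi--Yau categories of Dynkin
quivers, see Brav and Thomas \cite{BT} and Bapat, Deopurkar, and Licata
\cite{BDL}. Hara and Wemyss \cite{HW} proved connectedness for the null
categories of threefold flops, and Bayer and Macr\`\i\ \cite{BM} described a
simply-connected component for $\bC^3/\mu_3$. For $K3$ surfaces, Bayer and
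Bridgeland \cite{BB} settled the case of Picard number one. In any Picard
number, Ouchi \cite{Ou} proved that autoequivalences permute the components
transitively, and Fan, Lee, and Li \cite{FLL} have announced the
contractibility of the distinguished one.

We ask whether connectedness is a feature of the McKay correspondence in all
dimensions. Let $G\subset SL_d(\bC)$ be a finite group of diagonal matrices,
and let
$$
 \scD_G=D^b\coh_0^G\bC^d
$$
be the bounded derived category of $G$-equivariant coherent sheaves supported
at the origin. Let $\Sigma\subset\Stab\scD_G$ be the component containing the
stability conditions with the standard heart. Put $\one=(1,\dots,1)\in\bZ^d$.
We say that $G$ is \emph{$N$-sparse} if every $G$-invariant Laurent monomial
$x^\lambda$ with $\max_{i,j}|\lambda_i-\lambda_j|\le N$ satisfies
$\lambda\in\bZ\one$. Our main result is the following:

\begin{theorem}\label{th:main}
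There is an integer $N$ with the following property. If $d\ge4$ and
$G\subset SL_d(\bC)$ is $N$-sparse, then $\scD_G$ contains a spherical object
$S$ such that the components $T_S^m(\Sigma)$, $m\in\bZ$, are pairwise
distinct. In particular, $\Stab\scD_G$ has infinitely many connected
components, and the stabilizer of $\Sigma$ has infinite index in
$\Auteq\scD_G$.
\end{theorem}

Here $T_S$ is the twist functor of Seidel and Thomas \cite{ST}. Sparseness is
the typical case:

\begin{corollary}\label{cor:examples}
Let $d\ge4$.
\begin{enumerate}
\item Let $n>N$, let $X$ be a projective toric crepant resolution of
$u_1\cdots u_d=z^n$, and let $Z$ be the fiber over the origin. Then
$\Stab D^b\coh_ZX$ has infinitely many components.
\item Let $p>N$ be a prime. For all but a proportion at most
$(2N+1)^{d-1}/p$ of the weights $(a_1,\dots,a_d)\in\bF_p^d$ with sum zero, the
singularity $\frac1p(a_1,\dots,a_d)$ is isolated and $\Stab\scD_G$ has
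infinitely many components.
\end{enumerate}
\end{corollary}

On the mirror side, \cite{IUU} uses the fact that every spherical object
generated by the vanishing cycles of an $A_n$-singularity is represented by a
Lagrangian sphere. Our construction shows that this fails for other Milnor
fibers, starting in complex dimension three:

\begin{theorem}\label{th:mirror}
Let $d\ge3$ and $n>N$. The derived Fukaya category $\scF$, over $\bC$, of
$$
 M=\{x^n+y^n+z^n+w_1^2+\dots+w_{d-2}^2=1\}\subset\bC^{d+1}
$$
contains a spherical object $S$ which is generated by vanishing cycles and is
not isomorphic to any graded Lagrangian sphere. No non-zero power of $T_S$ is
induced by a graded symplectomorphism of $M$.
\end{theorem}

Disconnected spaces of stability conditions on smooth projective varieties
were found by Nordskova \cite{No} and by Ouchi and Yoshida \cite{OY}. Our way
of separating components follows theirs. Nordskova uses that a symmetry which
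is trivial on the Grothendieck group and fixes one stability condition fixes
its whole component. Ouchi and Yoshida use twists along different spherical
objects with the same class. We take complex conjugation as the symmetry.

The work lies in finding a spherical object that conjugation moves. Rigid
configurations of points and lines are a classical source of irrationalities
\cite{Ma,Mn,Va}, and they can be viewed as representations of posets. On the
other hand, $\scD_G$ receives a functor from the representations of a product
of $d-1$ chains. To reach $d=4$ we must therefore fit a configuration into a
product of only three chains. We do this at the level of derived categories,
using constructible sheaves on a square and a planar drawing of the
configuration.

These results leave two questions open. We do not decide whether
$\Stab\scD_G$ is connected for $d=3$, and we prove nothing about the
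fundamental group of $\Sigma$.

The paper is organized as follows. In \S\ref{sec:gen} we study conjugation and
powers of twist functors. In \S\ref{sec:MK} we construct an exceptional
representation of a poset, and in \S\ref{sec:embed} we embed the derived
category of this poset. Theorem \ref{th:main} and Corollary
\ref{cor:examples} are proved in \S\ref{sec:stab}, and Theorem
\ref{th:mirror} in \S\ref{sec:mirror}.

\section{Generalities}\label{sec:gen}

We write $\Hom^i(E,F)=\Hom(E,F[i])$. The sums of these spaces over all $i$ and
over $i\le j$ are denoted by $\Hom^*$ and $\Hom^{\le j}$. Stability conditions
are locally finite.

\subsection{Complex conjugation}

Put $R=\bC[x_1,\dots,x_d]$, graded by the character group $G^\vee$. The
standard heart $\scH\subset\scD_G$ is the category of finite-dimensional
nilpotent $G^\vee$-graded $R$-modules. Its simple objects $s_\chi$,
$\chi\in G^\vee$, are one-dimensional, and their classes form a basis of
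$K(\scD_G)$. Let $\sigma_0\in\Sigma$ be the stability condition with heart
$\scH$ whose central charge sends every $s_\chi$ to $\sqrt{-1}$.

Conjugation of coefficients is an automorphism of the graded ring $R$.
Restriction of scalars along it, with the $G^\vee$-grading unchanged, defines
an antilinear exact involution
$$
 c:\scD_G\to\scD_G,\qquad E\mapsto\overline E .
$$
It preserves $\scH$ and fixes each $s_\chi$, so it acts trivially on
$K(\scD_G)$. Stability conditions depend only on the triangulated structure.
Hence $c$ acts on $\Stab\scD_G$, without changing central charges.

\begin{lemma}[{cf.\ \cite[lemma 3.16]{No}}]\label{lem:fix}
The involution $c$ fixes every point of $\Sigma$.
\end{lemma}

\begin{proof}
The fixed locus is closed and contains $\sigma_0$. By
\cite[lemma 6.4]{Br1}, two stability conditions coincide if they have the same
central charge and their slicings are at distance less than $1$. If
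$c\sigma=\sigma$ and $\tau$ is at distance less than $1/2$ from $\sigma$, then
this applies to $\tau$ and $c\tau$. So the fixed locus is also open.
\end{proof}

\subsection{Powers of twist functors}

Consider an enhanced $d$-Calabi--Yau triangulated category with $d\ge2$, in
which all the spaces $\Hom^*(E,F)$ are finite-dimensional. An object $S$ is
\emph{spherical} if $\Hom^*(S,S)\cong\bC\oplus\bC[-d]$. By \cite{ST} it defines
an autoequivalence $T_S$ with exact triangles
\begin{equation}\label{eq:twist}
 \Hom^*(S,E)\otimes S\to E\to T_SE ,
\end{equation}
and $T_SS\cong S[1-d]$.

\begin{lemma}\label{lem:powers}
Let $S$ and $S'$ be spherical objects with $\Hom^{\le0}(S',S)=0$. Let $E$ be
an object such that $\Hom^*(S,E)$ and $\Hom^*(S',E)$ are non-zero and have the
same top degree. Then $T_S^kE\not\cong T_{S'}^kE$ for all sufficiently large
$k$.
\end{lemma}

\begin{proof}
Put $U=\Hom^*(S,E)$, and let $a$ be its top degree. Applying $T_S^r$ to
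\eqref{eq:twist} gives triangles
\begin{equation}\label{eq:steps}
 T_S^rE\to T_S^{r+1}E\to U\otimes S[1-r(d-1)] .
\end{equation}
Put $j=a-1+(k-1)(d-1)$. For $0\le r\le k$, the object $T_S^rE$ is then an
iterated extension of $E$ and objects $S[-i]$ with $i\le j$. Take $k$ so large
that $\Hom^{\le-j}(E,S)=0$.

Since $\Hom^{\le-1}(S,S)=0$, we have $\Hom^{-j-1}(T_S^{k-1}E,S)=0$. So
\eqref{eq:steps} for $r=k-1$ gives an injection of $(U^a)^\vee\ne0$ into
$\Hom^{-j}(T_S^kE,S)$.

In the same way, $T_{S'}^kE$ is an iterated extension of $E$ and objects
$S'[-i]$ with $i\le j$. For these,
$\Hom^{-j}(S'[-i],S)=\Hom^{i-j}(S',S)=0$. Hence $\Hom^{-j}(T_{S'}^kE,S)=0$.
\end{proof}

\subsection{Representations of posets}\label{sec:posets}

A representation $V$ of a finite poset $P$ consists of finite-dimensional
complex vector spaces $V_x$ and compatible linear maps $V_x\to V_y$ for
$x\le y$. These form an abelian category $\rep P$, which also carries a
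complex conjugation. The indecomposable projectives $P_x$ satisfy
$\Hom(P_x,P_y)=\bC$ if $y\le x$, and $\Hom(P_x,P_y)=0$ otherwise. The global
dimension is at most the length of a longest chain, and
\begin{equation}\label{eq:euler}
 \sum_i(-1)^i\dim\Ext^i(V,W)=\sum_{x\le y}\mu(x,y)\dim V_x\dim W_y ,
\end{equation}
where $\mu$ is the M\"obius function. Indeed, it suffices to check this for
projective $V$, where it is M\"obius inversion.

\section{The M\"obius--Kantor configuration}\label{sec:MK}

Let $\Pi$ be the poset with the seventeen elements $p_i$, $\ell_i$
$(i\in\bZ/8\bZ)$ and $t$, whose order is generated by
$$
 p_i,\ p_{i+1},\ p_{i+3}\ <\ \ell_i\ <\ t .
$$
Put $\rk p_i=0$, $\rk\ell_i=1$, and $\rk t=2$. The differences
$\pm1,\pm2,\pm3$ are distinct modulo $8$, so two of the triples
$\{i,i+1,i+3\}$ have at most one common element.

It is classical that this configuration can be realized in the complex
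projective plane but not in the real one \cite{Ma}. We repeat the computation,
since we also need it over the dual numbers.

Choose vectors $v_0,v_2,v_4,v_6$ spanning $\bR^3\subset\bC^3$ with
$v_0+v_2+v_4+v_6=0$. Any three of them form a basis. For odd $j$, put
\begin{equation}\label{eq:odd}
 v_j=v_{j+1}+a_jv_{j+3},
\end{equation}
so that $v_j,v_{j+1},v_{j+3}$ are dependent. Modulo $v_0$ we have
$$
 v_1\equiv v_2+a_1v_4,\qquad v_3\equiv-a_3v_2+(1-a_3)v_4 .
$$
Thus $\det(v_0,v_1,v_3)=0$ if and only if $a_3(1-a_1)=1$. By cyclic symmetry,
the conditions $\det(v_i,v_{i+1},v_{i+3})=0$ for even $i$ read
$$
 a_{j+2}=f(a_j)\quad(j\text{ odd}),\qquad f(a)=\frac1{1-a}.
$$
As $f^3$ is the identity, they force $a_1=f^4(a_1)=f(a_1)$. They are therefore
equivalent to
\begin{equation}\label{eq:quadratic}
 a_1=a_3=a_5=a_7=a,\qquad a^2-a+1=0 .
\end{equation}
This computation is valid over any commutative $\bC$-algebra.

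Take $a=\zeta=\exp(\pi\sqrt{-1}/3)$, and define $V\in\rep\Pi$ by
$$
 V_{p_i}=\bC v_i,\qquad V_{\ell_i}=\bC v_i+\bC v_{i+1},\qquad V_t=\bC^3,
$$
with the inclusions as structure maps. Its conjugate $\overline V$ is given by
the other root $\overline\zeta$.

\begin{proposition}\label{prop:V}
\begin{enumerate}
\item $V$ is exceptional, that is, $\Ext^*(V,V)=\bC$.
\item $\Ext^i(V,\overline V)=\Ext^i(\overline V,V)=0$ for $i\ne1,2$.
\end{enumerate}
\end{proposition}

\begin{proof}
Chains in $\Pi$ have length at most two, so $\Ext^i$ vanishes for $i\ge3$.

A morphism from $V$ to $V$ or to $\overline V$ is determined by an
endomorphism of $\bC^3$. This has $v_0,v_2,v_4,v_6$ as eigenvectors, so it is
a scalar. Hence $\Hom(V,V)=\bC$. Since $v_2+\zeta v_4$ and
$v_2+\overline\zeta v_4$ are independent, $\Hom(V,\overline V)=0$. Together
with its conjugate, this proves (ii).

A self-extension of $V$ is a representation $\widetilde V$ by free modules
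over $\bC[\epsilon]/(\epsilon^2)$, with an identification
$\widetilde V/\epsilon\widetilde V=V$. Its structure maps are split injections,
because they are injective modulo $\epsilon$. For even $i$, lift $v_i$ to a
generator of $\widetilde V_{p_i}$. After rescaling by units congruent to $1$,
these four lifts have sum zero. They identify $\widetilde V_t$ with
$V_t\otimes\bC[\epsilon]/(\epsilon^2)$ in such a way that they become the
constant vectors $v_i$. For odd $j$, the module $\widetilde V_{\ell_j}$ is
spanned by $v_{j+1}$ and $v_{j+3}$. So $\widetilde V_{p_j}$ has a generator of
the form \eqref{eq:odd} with $a_j\equiv\zeta$ modulo $\epsilon$. The remaining
incidences give \eqref{eq:quadratic}. Since $\zeta$ is a simple root, we get
$a_j=\zeta$. Hence all the submodules $\widetilde V_{p_i}$ and
$\widetilde V_{\ell_i}$ are constant, and $\Ext^1(V,V)=0$.

Finally, $\mu=-1$ on the $24$ pairs $p_j<\ell_i$ and on the $8$ pairs
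$\ell_i<t$, while $\mu(p_i,t)=2$. By \eqref{eq:euler},
$$
 1+\dim\Ext^2(V,V)=(8+8\cdot4+9)-24\cdot2-8\cdot6+8\cdot2\cdot3=1 .
$$
This proves (i).
\end{proof}

\section{Embedding into a product of three chains}\label{sec:embed}

Write $[k]$ for the chain $0<1<\dots<k$. In this section we prove the
following:

\begin{proposition}\label{prop:embed}
For some integer $h\ge1$, there is a fully faithful exact functor
$$
 \Phi:D^b\rep\Pi\to D^b\rep\bigl([2h]\times[2h]\times[2]\bigr)
$$
which commutes with complex conjugation.
\end{proposition}

The strategy is to represent the elements of $\Pi$ by closed subsets of a
square, ordered by inclusion. The square accounts for two of the chains. The
constant sheaves on these subsets have the correct morphisms whenever the rank
does not increase. The third chain removes all the other morphisms.

\subsection{Sheaves on a square}

Let $I_h$ be the face poset of the interval $[0,h]$ subdivided at the integers.
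Its Hasse diagram is a zigzag with $2h+1$ vertices. The product
$I_h\times I_h$ is the face poset of the square $Q=[0,h]^2$ subdivided into
unit squares. Its representations are the sheaves on $Q$ which are
constructible for this subdivision, and the Ext groups of representations
agree with those of sheaves (cf.\ \cite[\S8.1]{KS}).

For a closed subcomplex $D\subset Q$, let $\bC_D$ be the constant sheaf on $D$
extended by zero. The functor $\Hom^*(\bC_D,-)$ is cohomology with supports in
$D$, so that
\begin{equation}\label{eq:local}
 \Hom^*(\bC_D,\bC_{D'})=H^*(D',D'\setminus D;\bC).
\end{equation}
Suppose that $D'$ is contractible. Then \eqref{eq:local} vanishes if
$D'\setminus D$ is contractible (in particular non-empty). If $D'\subset D$,
it is one-dimensional and spanned by the restriction map.

\subsection{A planar model of $\Pi$}

\begin{lemma}\label{lem:planar}
For some $h$, there are contractible closed subcomplexes $D_x\subset Q$,
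$x\in\Pi$, such that the following hold whenever $\rk y\le\rk x$:
\begin{enumerate}
\item if $y\le x$, then $D_y\subset D_x$;
\item if $y\not\le x$, then $D_y\setminus D_x$ is contractible.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider the graph with vertex set $\bZ/8\bZ$ and edges $\{i,i+1\}$ and
$\{i,i+2\}$. It is the edge graph of a square antiprism, with the even
vertices on one square and the odd vertices on the other. So it is planar. Its
sixteen edges are partitioned into the eight paths
$$
 \gamma_i=(i,\ i+1,\ i+3),
$$
and each vertex is the middle vertex of exactly one of them.

Every vertex has degree four. Hence the graph can be drawn without crossings
in the square lattice, with vertices at lattice points $q_i$ and edges along
lattice paths \cite{Vl}. Dilate the drawing by the factor four, and let $Q_i$
be the closed square of side two centered at $q_i$. These squares are pairwise
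disjoint. Each $Q_i$ meets the drawing exactly in the four unit segments from
$q_i$ to the midpoints of its sides, one for each edge at $q_i$. After a
translation, everything lies in $Q=[0,h]^2$ for some $h$. Put
$$
 D_{p_i}=\{q_i\},\qquad D_{\ell_i}=\gamma_i\cup Q_{i+1},\qquad D_t=Q .
$$
Thus $D_{\ell_i}$ is a square with two disjoint whiskers, which end at $q_i$
and $q_{i+3}$. It is contractible, and it contains $q_j$ if and only if
$p_j<\ell_i$.

This proves the assertions except for $y=\ell_i$ and $x=\ell_j$ with $i\ne j$.
The paths $\gamma_i$ and $\gamma_j$ have no common edge and at most one common
vertex. So there are four cases:
\begin{itemize}
\item They have no common vertex. Then $D_{\ell_i}\cap D_{\ell_j}$ is empty.
\item The common vertex is an end of both. Then the intersection is the tip of
a whisker of $D_{\ell_i}$.
\item It is an end of $\gamma_i$ and the middle of $\gamma_j$. Then the
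intersection is the last unit segment of a whisker of $D_{\ell_i}$.
\item It is the middle of $\gamma_i$ and an end of $\gamma_j$. Then the
intersection is a slit in $Q_{i+1}$, from the center to the midpoint of a side
which carries no whisker of $D_{\ell_i}$.
\end{itemize}
In each case $D_{\ell_i}\setminus D_{\ell_j}$ is contractible.
\end{proof}

\subsection{The proof of Proposition \ref{prop:embed}}

Let $L_0,L_1,L_2$ be the indecomposable projective representations of $[2]$.
Thus $\Hom^*(L_r,L_s)$ is $\bC$ for $s\le r$ and zero for $s>r$. For
$x\in\Pi$, put
$$
 F_x=\bC_{D_x}\boxtimes L_{\rk x}\in\rep(I_h\times I_h\times[2]).
$$
By the K\"unneth formula, $\Hom^*(F_x,F_y)=0$ if $\rk y>\rk x$. In the other
cases we apply \eqref{eq:local} and Lemma \ref{lem:planar}. Altogether,
$$
 \Hom^*(F_x,F_y)=
 \begin{cases}
  \bC\ \text{in degree zero}&\text{if }y\le x,\\
  0&\text{otherwise.}
 \end{cases}
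$$
The generators are the tensor products of restriction maps with the inclusions
$L_r\subset L_s$, and the composite of two generators is again the generator.
So $P_x\mapsto F_x$ defines an additive functor on the projective
representations of $\Pi$. Applying it termwise to bounded complexes of
projectives gives an exact functor
$$
 D^b\rep\Pi\to D^b\rep(I_h\times I_h\times[2]).
$$
It induces isomorphisms on $\Hom^*(P_x,P_y)$, and hence is fully faithful.

The posets $I_h$ and $[2h]$ are two orientations of the Dynkin diagram
$A_{2h+1}$. Reflection functors give a tilting complex, defined over $\bQ$,
which induces $D^b\rep I_h\cong D^b\rep[2h]$ \cite{Ha}. External tensor
products of tilting complexes are tilting, so we obtain
$$
 D^b\rep(I_h\times I_h\times[2])\cong D^b\rep([2h]\times[2h]\times[2]).
$$
Let $\Phi$ be the composite. Both functors are defined over $\bQ$, so $\Phi$
commutes with conjugation. \qed

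\section{Disconnectedness of $\Stab\scD_G$}\label{sec:stab}

Fix $h$ as in Proposition \ref{prop:embed}, and put $N=4h+1$. In this section
$d\ge4$ and $G$ is $N$-sparse.

\subsection{From exceptional objects to spherical objects}

Identify $[2h]\times[2h]\times[2]$ with the box
$$
 B=[2h]\times[2h]\times[2]\times\{0\}^{d-3}\subset\bZ^d .
$$
Representations of $B$ are the same as finite-dimensional $\bZ^d$-graded
$R$-modules concentrated in degrees belonging to $B$. Coarsening the grading
along $\bZ^d\to G^\vee$ gives an exact functor
$$
 \iota:D^b\rep B\to\scD_G
$$
which commutes with conjugation. The next lemma is a graded form of the
familiar formula for push-forward to a Calabi--Yau variety from a divisor
(cf.\ \cite{ST}).

\begin{lemma}\label{lem:push}
For $E,F\in D^b\rep B$, we have
$$
 \Hom^i_{\scD_G}(\iota E,\iota F)\cong
 \Hom^i(E,F)\oplus\Hom^{d-i}(F,E)^\vee .
$$
\end{lemma}

\begin{proof}
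The left-hand side is the sum of the graded pieces $\Ext^i_R(E,F)_\lambda$
over the $\lambda\in\bZ^d$ for which $x^\lambda$ is invariant. By the Koszul
resolution and d\'evissage, such a piece vanishes unless
$$
 \lambda=b-b'-e\quad\text{with }b,b'\in B,\ e\in\{0,1\}^d .
$$
In that case $|\lambda_j-\lambda_k|\le4h+1$ for all $j,k$, so
$\lambda\in\bZ\one$ by sparseness. Moreover $\lambda_d\in\{0,-1\}$, because
$d\ge4$. Hence only $\lambda=0$ and $\lambda=-\one$ contribute.

The piece for $\lambda=0$ is $\Hom^i(E,F)$. To see this, take a graded free
resolution of $E$ with generators in degrees belonging to $\bZ_{\ge0}^d$.
Restriction to $B$ sends each free summand to a projective representation or
to zero, and does not change its degree-zero maps to $F$.

Graded Serre duality gives
$\Ext^i_R(E,F)_{-\one}\cong\Ext^{d-i}_R(F,E)_0^\vee$, which is the second
summand.
\end{proof}

Put $S=\iota\Phi(V)$, so that $\overline S\cong\iota\Phi(\overline V)$.
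Propositions \ref{prop:V} and \ref{prop:embed} and Lemma \ref{lem:push} give
the following:

\begin{corollary}\label{cor:S}
The objects $S$ and $\overline S$ are spherical, and
$\Hom^{\le0}(\overline S,S)=0$.
\end{corollary}

\subsection{The proof of Theorem \ref{th:main}}

Since $S\ne0$, there is a simple object $s\in\scH$ with $\Hom^*(S,s)\ne0$. As
$\overline s\cong s$, the space $\Hom^*(\overline S,s)$ has the same graded
dimension. By Corollary \ref{cor:S} and Lemma \ref{lem:powers},
\begin{equation}\label{eq:moved}
 c(T_S^ks)\cong T_{\overline S}^ks\not\cong T_S^ks
 \quad\text{for all sufficiently large }k .
\end{equation}

Suppose that two of the components $T_S^m(\Sigma)$ coincide. Then $T_S^k$
preserves $\Sigma$ for arbitrarily large $k$. For such $k$, Lemma
\ref{lem:fix} shows that $c$ fixes $T_S^k\sigma_0$, and hence preserves its
heart $T_S^k\scH$. So $c$ permutes the simple objects $T_S^ks_\chi$ of this
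heart. Their classes are pairwise distinct, and $c$ acts trivially on
$K(\scD_G)$. Therefore $c$ fixes each of them, which contradicts
\eqref{eq:moved}. \qed

\begin{remark}
By \eqref{eq:moved}, no non-zero power of $T_S$ commutes with $c$ on
isomorphism classes of objects. Thus the autoequivalences defined over $\bR$
form a subgroup of infinite index in $\Auteq\scD_G$. This subgroup contains
the twists along all the simple objects, which for $d=2$ generate the affine
braid group of \cite{IUU}.
\end{remark}

\subsection{The proof of Corollary \ref{cor:examples}}

(i) Let $G$ be the group of all diagonal matrices in $SL_d(\bC)$ whose entries
are $n$th roots of unity. Its invariants are generated by $u_i=x_i^n$ and
$z=x_1\cdots x_d$, with the relation $u_1\cdots u_d=z^n$. A Laurent monomial
$x^\lambda$ is invariant if and only if all the $\lambda_i$ are congruent
modulo $n$. So $G$ is $N$-sparse for $n>N$. By Kawamata \cite{Ka}, a projective
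toric crepant resolution of an abelian quotient $\bC^d/G$ is derived
equivalent to $[\bC^d/G]$ over $\bC^d/G$. This equivalence restricts to
$D^b\coh_ZX\cong\scD_G$, and Theorem \ref{th:main} applies.

(ii) The weights are parametrized by $(a_1,\dots,a_{d-1})\in\bF_p^{d-1}$.
Modulo $\bZ\one$, an exponent $\lambda$ violating sparseness can be taken with
$\lambda_d=0$ and $|\lambda_i|\le N$. There are fewer than $(2N+1)^{d-1}$
non-zero exponents of this form. Since $p>N$, each of them imposes a
non-trivial linear condition $\sum\lambda_ia_i=0$, which gives the bound.
Sparseness implies that no $x_i$ is invariant. So $G$ acts freely outside the
origin, and the singularity is isolated. \qed

\section{Spherical objects on Milnor fibers}\label{sec:mirror}

Here we prove Theorem \ref{th:mirror}. Let $\scF$ be the derived Fukaya
category of closed exact graded Lagrangian branes in $M$ \cite{Se1}. It is
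obtained by extension of scalars from the category with real coefficients, and
so carries a complex conjugation. This fixes every graded Lagrangian sphere.

Let $\scB$ be the full $A_\infty$-subcategory on a distinguished basis of
vanishing cycles, let $\scA\subset\scB$ be the directed subcategory, and let
$\jmath:D^b\scA\to\scF$ be the induced functor. We use two known results.

\begin{enumerate}
\item Poincar\'e duality identifies the $\scA$-bimodule $\scB/\scA$ with
$\scA^\vee[-d]$ (Seidel \cite{Se1,Se2}). Hence for $E,F\in D^b\scA$ there is a
long exact sequence
\begin{equation}\label{eq:les}
 \cdots\to\Hom^i(E,F)\to\Hom^i(\jmath E,\jmath F)
 \to\Hom^{d-i}(F,E)^\vee\to\cdots .
\end{equation}
\item Let $\mathfrak A_m$ be the directed graded category with objects
$C_1,\dots,C_m$ whose only morphisms, apart from multiples of identities, are
$\hom(C_i,C_{i+1})=\bC[-1]$. For the polynomial $\sum x_i^{n_i}$ and a suitable
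distinguished basis, $\scA$ is quasi-equivalent to
$\bigotimes_i\mathfrak A_{n_i-1}$ (Futaki and Ueda \cite{FU}).
\end{enumerate}

In our case $\scA\simeq\mathfrak A_{n-1}^{\otimes3}$, so that
$D^b\scA\cong D^b\rep([n-2]^3)$. This equivalence can be chosen over $\bR$.
Indeed, a minimal model of $\scA$ over $\bR$ has no higher products for degree
reasons. It is thus a real form of the graded category
$\mathfrak A_{n-1}^{\otimes3}$ with the same objects. An automorphism of that
category fixing the objects rescales the edges of the grid compatibly with all
its squares, and so comes from rescaling at the vertices. These automorphisms
form a split torus, and Hilbert's Theorem 90 shows that the real form is the
standard one.

Since $n-2\ge2h\ge2$, the box $[2h]\times[2h]\times[2]$ is a lower set in
$[n-2]^3$. Extension by zero is fully faithful on derived categories, by the
argument with projective resolutions in Lemma \ref{lem:push}. So we may regard
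$\Phi(V)$ as an object of $D^b\scA$. Put $S=\jmath\Phi(V)$, so that
$\overline S\cong\jmath\Phi(\overline V)$.

By Proposition \ref{prop:V}(i) and \eqref{eq:les}, $S$ is spherical. Since
$d\ge3$, Proposition \ref{prop:V}(ii) and \eqref{eq:les} give
$\Hom^{\le0}(\overline S,S)=0$. In particular $S\not\cong\overline S$, so $S$
is not isomorphic to a graded Lagrangian sphere.

Since $S$ is generated by vanishing cycles, one of them, say $L$, satisfies
$\Hom^*(S,L)\ne0$. By Lemma \ref{lem:powers}, $T_S^kL$ is not isomorphic to its
conjugate $T_{\overline S}^kL$ for large $k$. If a non-zero power of $T_S$ were
induced by a graded symplectomorphism, then $T_S^kL$ would be isomorphic to a
graded Lagrangian sphere for arbitrarily large $k$. This is a contradiction.
\qed

\end{document}
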